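\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\e}{\varepsilon}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\sur}{\mathsf{sur}}
\newcommand{\Red}{\textsc{Reduce}}
\newcommand{\hp}{\hat p}
\newcommand{\T}{\mathcal T}

\title{Beating Factor 2 for Restricted Assignment\\ in Polynomial Time and in All Symmetric Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In the restricted assignment problem, each job has a size and a set of machines that may run it, and the goal is to balance the loads. A schedule with makespan at most twice the optimum has been computable since 1990. The optimal \emph{value} can be estimated within a smaller constant, but finding a correspondingly good schedule has required quasi-polynomial time. We remove this gap.
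\begin{itemize}[noitemsep]
\item We give a deterministic polynomial-time $(2-10^{-7})$-approximation for makespan minimization in the restricted assignment problem, with arbitrary job sizes.
\item We compute, in polynomial time, one schedule that is a $(2-10^{-17})$-approximation for \emph{every} monotone, symmetric norm of the load vector simultaneously. The previous factor was $2$.
\end{itemize}
Both results come from a recursive local search that repairs overloaded machines. It uses an LP solution to decide which \emph{part} of a machine to protect, and it shows that search paths need only one step on which nothing is gained.
\end{abstract}

\section{Introduction}

An instance of \emph{restricted assignment} has $m$ machines and $n$ jobs. Job $j$ has an integer size $p_j>0$ and a nonempty set of \emph{eligible} machines. A schedule places each job on an eligible machine, and so induces a vector of machine loads. The classical objective is the largest load, or makespan. Chakrabarty and Swamy~\cite{CS19} put this objective in a much wider setting by asking to minimize an arbitrary monotone, symmetric norm of the load vector. For unrelated machines, they obtained a constant factor for every such norm and factor $2$ for the sum of the $\ell$ largest loads. Ibrahimpur and Swamy~\cite{IS21} later reached $2+\e$ for every such norm.

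These guarantees stop at the factor $2$ of Lenstra, Shmoys and Tardos~\cite{LST90} for makespan, and restricted assignment has been the main testing ground for going below it. Svensson~\cite{Sve12} showed that the optimal makespan can be estimated within $33/17+\e$. Jansen and Rohwedder improved this to $11/6+\e$~\cite{JR17} and showed how to find such a schedule in quasi-polynomial time~\cite{JR20}. In polynomial time, constants below $2$ were known only for special cases, such as graph balancing~\cite{EKS14} and instances with two job sizes~\cite{CKL15,Ann19}.

\emph{Our main result is a polynomial-time algorithm for general restricted assignment whose approximation factor is a constant smaller than $2$} (Theorem~\ref{thm:makespan}).

\medskip\noindent{\bf Implications for minimum-norm and simultaneous optimization.}
Azar, Epstein, Richter and Woeginger~\cite{AERW04} showed that restricted assignment admits a schedule that is $2$-approximate in all $\ell_p$-norms at once. Goel and Meyerson~\cite{GM06} extended this to all monotone, symmetric norms. \emph{We obtain a simultaneous factor below $2$ for all these norms} (Theorem~\ref{thm:norms}). To our knowledge, even the existence of such a schedule was not known.

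Our constants are very close to $2$, and the exponent of the running time is enormous. We have optimized neither. The results do not cover general unrelated machines, where simultaneous constant factors are impossible~\cite{AERW04}.

\medskip\noindent{\bf Other related work.}
Our search descends from the alternating-tree method that Asadpour, Feige and Saberi~\cite{AFS12} brought to max-min allocation and Svensson~\cite{Sve12} adapted to makespan. Capping the value of large jobs, and charging to small jobs that cannot move, are ideas from~\cite{JR17}. Polynomial running time through geometrically growing layers and lazy updates is due to Annamalai, Kalaitzis and Svensson~\cite{AKS17}, following Pol\'a\v{c}ek and Svensson~\cite{PS16}. Disjoint alternating paths and their matroid structure are used in~\cite{AKS17,Ann19,DRZ20}, and a recursive form of the search appears in~\cite{BLMRS24}.

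\section{Technical overview and organization}

\noindent{\bf From all norms to a repair problem (Section~\ref{sec:norms}).}
We reduce both results to one task. Given a threshold $t$ and a schedule, bring almost all machines down to load $(2-\e)t$ without adding jobs to the others. The number of exceptions should be proportional to the load that an optimal schedule has above $t$.

\medskip\noindent{\bf Search by surplus (Section~\ref{sec:setup}).}
Let $t=1$. We give every job a value and \emph{freeze} a set of machines that hold more value than the LP can put on them. The difference is their \emph{surplus}. A positive surplus forces the LP to send jobs elsewhere. To follow it, we prepare \emph{sites} for large jobs by evicting small jobs. A site can lower the surplus slightly, but a machine that rejects an evicted job raises it by a constant. We freeze the sites and the rejecting machines and recurse on this larger set.

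\medskip\noindent{\bf Steps without gain (Section~\ref{sec:select}).}
The difficulty is that job sizes need not have a gap. A huge job may displace a medium job, which displaces another huge job, and so on. Nothing is gained along such a chain, but each link must be protected from the deeper calls, at a small cost. We let a huge job \emph{join} a medium job whenever they fit together. A displacement is then needed only on a machine with many immovable small jobs, and the LP pays a constant for using such a machine. As a result, one step without gain per path is enough.

\medskip\noindent{\bf Freezing part of a machine (Sections~\ref{sec:setup} and~\ref{sec:reduce}).}
Joining creates machines with two large jobs, and we cannot control which one a deeper call removes. If the huge job stays, the machine seems to lose its surplus without becoming usable. Here we consult the LP solution. Either the machine has spare value, and joining is never needed on it, or very large jobs are rare on it in the LP. In the latter case we freeze the huge job and leave open the room that the LP normally uses. The surplus then lasts until that job leaves.

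\section{Preliminaries}

Write $a^+=\max\{a,0\}$, and let $\Top_\ell(v)$ be the sum of the $\ell$ largest entries of $v\ge0$. We use the proxy of~\cite{CS19}:
\begin{equation}\label{eq:proxy}
\Top_\ell(v)=\min_{t\ge0}\Bigl(\ell t+\sum_i(v_i-t)^+\Bigr).
\end{equation}
If $\Top_\ell(v)\le\alpha\Top_\ell(o)$ for all $\ell$, then $f(v)\le\alpha f(o)$ for every monotone, symmetric norm $f$~\cite{GM06}.

\begin{fact}[\cite{ST93}]\label{fact:st}
A fractional assignment can be rounded, within its support, so that each load grows by at most the largest size that was fractionally on the machine. If the jobs of size at least $s$ have total fraction at most $1$ on a machine, it receives at most one of them.
\end{fact}

\noindent{\bf Linkages.}
Consider a digraph with \emph{sources} and \emph{targets}, where targets have no outgoing arcs. A \emph{linkage} is a set of vertex-disjoint source--target paths. The following are standard consequences of the max-flow min-cut theorem.

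\begin{fact}\label{fact:link}
\begin{enumerate}[(i),noitemsep]
\item Any linkage can be augmented to a maximum one that uses all of its sources and targets. The size of a maximum linkage is a submodular function of the set of sources. It equals the smallest number of vertices meeting all source--target paths.
\item Suppose a linkage of size $r$ covers all targets. Then there are sets $D,C$ of non-targets, with $|C|\le r$, such that $D\cup C$ contains all sources and all non-target out-neighbors of $D$. Moreover, if one new target with an in-neighbor in $D$ is added, then some linkage covers all $r+1$ targets.
\end{enumerate}
\end{fact}

Throughout, $\e=10^{-7}$ and $\tau=2-\e$.

\section{Reducing all-norm optimization to repair}\label{sec:norms}

A \emph{partial schedule} may leave jobs unassigned. Its \emph{$t$-defect} is the total size of the unassigned jobs plus $\sum_i(\text{load of }i-t)^+$. Sections~\ref{sec:setup}--\ref{sec:reduce} prove the following.

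\begin{theorem}[Repair]\label{thm:repair}
Suppose all sizes are rational and at most $t$. Given any schedule, we can find in polynomial time a new schedule and a set $B$ of machines such that:
\begin{enumerate}[(a),noitemsep]
\item each machine in $B$ holds a subset of its old jobs;
\item each other machine has load at most $\tau t$ and at most one job larger than $0.7t$;
\item $|B|\le18X/t$, where $X$ is the least $t$-defect of a partial schedule.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:makespan}
There is a deterministic polynomial-time $(2-10^{-7})$-approximation for makespan minimization in the restricted assignment problem.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:repair} returns $B=\emptyset$ whenever $t$ is at least the optimum. Binary search over the integers $t\ge\max_jp_j$ finds a value, at most the optimum, for which $B=\emptyset$.
\end{proof}

\begin{theorem}\label{thm:norms}
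Let $\delta=10^{-17}$. In deterministic polynomial time we can find a schedule whose load vector $v$ satisfies $f(v)\le(2-\delta)f(o)$ for every monotone, symmetric norm $f$ and the load vector $o$ of every schedule.
\end{theorem}

We first sort the machines and jobs into levels.

\begin{lemma}\label{lem:levels}
We can compute levels $\lambda_i\ge0$ for machines and $\lambda(j)\ge0$ for jobs such that the following hold, where $\hp_j=\min\{p_j,\lambda(j)\}$.
\begin{enumerate}[(i),noitemsep]
\item Job $j$ is eligible only on machines of level at least $\lambda(j)$.
\item The jobs of level $\lambda$ have total $\hp$-size equal to $\lambda$ times the number of machines of level $\lambda$.
\item We can find a schedule that places each job on a machine of its own level. In it, machine $i$ has $\hp$-load at most $2\lambda_i$ and at most one job with $\hp_j<p_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
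For a set $U$ of machines, let $J(U)$ be the jobs eligible only in $U$. Let $\lambda$ be the largest $t>0$ for which some $U\ne\emptyset$ has $\sum_{j\in J(U)}\min\{p_j,t\}\ge t|U|$, and take a maximal such $U$. Since $\lambda$ is a rational with denominator at most $m$, both can be found by binary search and minimum cuts.

At $t=\lambda$, no set satisfies the inequality strictly. By Hall's condition, $J(U)$ can therefore be spread over $U$ with $\hp$-load exactly $\lambda$ on each machine. Give $U$ and $J(U)$ level $\lambda$, round by Fact~\ref{fact:st}, delete them, and repeat. The ratio $\min\{p_j,t\}/t$ is non-increasing in $t$, so the maximality of $U$ makes the next level smaller. If no $t$ exists, the remaining jobs can be matched to distinct machines, and everything left gets level $0$.
\end{proof}

\noindent{\bf Algorithm.}
Start with the schedule of Lemma~\ref{lem:levels}. The \emph{band} of $t'$ consists of the machines with level in $[(1-\e/4)t',t']$. Go through the powers $t'$ of $1+\e/100$ with a nonempty band, in decreasing order. For each, apply Theorem~\ref{thm:repair} with threshold $t'$ and sizes $\hp$ to the band and the jobs currently on it. These jobs have levels in the same interval, by (i) and because jobs of lower level have not moved yet.

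\begin{proof}[{\bf Proof of Theorem~\ref{thm:norms}}]
Call a machine \emph{repaired} if it is outside $B$ in some application. Its final $\hp$-load is then at most $\tau\lambda_i/(1-\e/4)\le(2-\e/2)\lambda_i$. Its jobs have level at least $(1-\e/4)\lambda_i$, and by (b) at most one of them has $\hp_j<p_j$. Any other machine holds a subset of its initial jobs.

Fix $o$ and $t>0$, and put $X=\sum_i(o_i-t)^+$. Let $L_i$ be the final load of $i$ under the sizes $s_j=\min\{p_j,\max\{\lambda(j),t\}\}$. Put $G=\sum_j(p_j-s_j)$ and $A=\sum_i(\lambda_i-t)^+$. By (i) and (ii), the jobs of level above $t$ overfill the machines of level above $t$ by $A$ plus their share of $G$. Each other job adds at least $(p_j-t)^+$ to $X$. Hence $A+G\le X$.

Choose a power $t'\in[(1+\e/10)t,(1+\e/8)t]$. In $o$, the jobs treated with the band of $t'$ lie in the band or on machines of higher level. The latter machines are already filled above $t'$ by jobs of higher level. So the least $t'$-defect in this application is at most $X$, and at most $18X/t$ machines of the band are unrepaired.

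Call $i$ \emph{good} if it is repaired or its initial $\hp$-load is at most $1.5\lambda_i$. By (ii), at least a third of each level is good. On each machine at most one job has $s_j\ne\hp_j$, and $s_j-\hp_j\le(t-\lambda(j))^+$. This gives
\[
L_i\le(2-\e/4)\max\{\lambda_i,t\}\ \text{ for good }i,\qquad L_i\le\lambda_i+\max\{\lambda_i,t\}\ \text{ for all }i.
\]
We now bound $(L_i-(2-\delta)t)^+$.
\begin{itemize}[noitemsep]
\item For a good machine it is at most $(2-\e/4)(\lambda_i-t)^+$.
\item For any other machine it is $0$ below the band, at most $2(\lambda_i-t)^++\delta t$ in the band, and at most $(2+10\delta/\e)(\lambda_i-t)$ above the band.
\end{itemize}
Summing, and using $\delta=\e^2/1000$,
\[
\sum_i\bigl(v_i-(2-\delta)t\bigr)^+\le G+\Bigl(2-\frac{\e}{12}+\frac{7\delta}{\e}\Bigr)A+18\delta X\le(2-\delta)X .
\]
By~\eqref{eq:proxy} and continuity at $t=0$, we get $\Top_\ell(v)\le(2-\delta)\Top_\ell(o)$ for every $\ell$.
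\end{proof}

\section{LP relaxation, valid machines and barriers}\label{sec:setup}

From now on we scale so that $t=1$. We use the constants
\begin{gather*}
b=0.6,\qquad c=0.63,\qquad d=0.631,\qquad \mu=10^{-5},\\
\eta=10^{-8},\qquad \theta=10^{-11},\qquad \nu=10^{-14},\qquad \kappa=10^{-23}.
\end{gather*}
A job is \emph{small} if $p_j\le b$, and \emph{large} otherwise. A large job is \emph{huge} if $p_j>c+2\e$, and \emph{medium} otherwise. The \emph{value} of $j$ is $z_j=p_j$ if $j$ is small, and $z_j=\min\{p_j-2\e,c\}$ if $j$ is large. The \emph{small load} of a machine is the total size of its small jobs.

\subsection{Linear programming relaxation}

Let $g$ range over the large jobs and a symbol $\emptyset$ with $p_\emptyset=z_\emptyset=0$. Variable $y_{ig}$ says that $g$ is the large job of machine $i$. Variable $x_{igj}$ says that, in addition, small job $j$ is on $i$. Variables for ineligible pairs are $0$. The constraints are
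\[
\sum_gy_{ig}=1,\qquad 0\le x_{igj}\le y_{ig},\qquad y_{ig}\ge0,\qquad \sum_jp_jx_{igj}\le(1-p_g)y_{ig},
\]
and each job is covered at most once. We minimize the total value of the uncovered job fractions. Fix an optimal solution, and let $X_0$ be its objective value.

\begin{claim}\label{clm:x0}
$X_0\le3X$.
\end{claim}

\begin{proof}
Take a partial schedule of defect $X$. On each machine, keep only the largest large job, and then drop fractions of small jobs until the load is at most $1$. If small jobs are dropped, the total size dropped equals the excess over $1$. If only large jobs are dropped, their size $P$ exceeds $b$ and the excess is at least $P-0.4\ge P/3$.
\end{proof}

For weights $0\le\omega\le z$, put $E_i(\omega)=\sum_g\omega_gy_{ig}+\sum_{g,j}\omega_jx_{igj}$. Then $E_i(\omega)\le1$, and
\begin{equation}\label{eq:cover}
\sum_j\omega_j\le X_0+\sum_iE_i(\omega).
\end{equation}
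If the small jobs eligible on $i$ have total weight $s$, then also
\begin{equation}\label{eq:config}
E_i(\omega)\le\max_{g\text{ eligible on }i\text{, or }g=\emptyset}\bigl(\omega_g+\min\{s,1-p_g\}\bigr).
\end{equation}

Machine $i$ is \emph{slack} if $E_i(z)\le1-\mu$. Otherwise, it is \emph{fine} if $\sum_gz_gy_{ig}\le b$, and \emph{coarse} if not.

\begin{claim}\label{clm:coarse}
On a coarse machine, the jobs with size outside $(b,d]$ contribute at most $0.41$ to $E_i(z)$.
\end{claim}

\begin{proof}
We have $1-\mu<E_i(z)\le1-\sum_g(p_g-z_g)y_{ig}$. So the jobs larger than $d$ have total fraction below $\mu/(d-c)=0.01$. The jobs in $(b,d]$ therefore contribute more than $0.59$.
\end{proof}

\subsection{Valid machines}

A machine is \emph{valid} if it is in one of three states.
\begin{itemize}[noitemsep]
\item \emph{Plain:} it has no huge job, at most two medium jobs, and load at most $\tau$.
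\item \emph{Relay:} it has exactly one huge job, and its other jobs have total size at most $1-\e$.
\item \emph{Gate:} it is not slack, plain or a relay. It has exactly two large jobs, of sizes $p'\le p$ with $p'\le d$, and its small load is at most $\tau-d-p$.
\end{itemize}
Valid machines satisfy part (b) of Theorem~\ref{thm:repair}, and removing a job preserves validity. A machine is \emph{light} if it is plain with load at most $1-\e$. Adding any large job to a light machine, or replacing the huge job of a relay by any large job, gives a valid machine.

An invalid machine has two large jobs, or a huge job and further load above $1-\e$, or load above $\tau$. In each case its jobs have value at least $1.19$.

\subsection{Barriers}

A \emph{barrier} $\Phi$ is a set of machines, each in one of the following modes.

\begin{center}\small
\begin{tabular}{l|l|l|l|c}
mode & frozen jobs & may still receive & capacity & size\\\hline
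full & all & nothing & $1-\mu$ if slack, else $1$ & 2\\
upper & the large jobs & small jobs, up to small load $1-\e$ & $0.615$ if fine, $c$ if coarse & 1\\
slotted & those not in $(b,d]$ & a job in $(b,d]$, if it has none & $0.42$ & 1
\end{tabular}
\end{center}

A machine enters upper mode only when it is not slack and its only large job is huge. It enters slotted mode only when it is a coarse gate with a job larger than $d$. In both cases the permitted additions keep it valid, even after some of its jobs have left. By the definitions and Claim~\ref{clm:coarse}, \emph{the capacity is at least the contribution to $E_i(z)$ of the kinds of jobs that the mode freezes}.

The \emph{surplus} of a machine in $\Phi$ is the value of its frozen jobs minus its capacity. Let $\sur(\Phi)$ be the total surplus and $|\Phi|$ the total size. When we add a machine to a barrier or raise its mode to full, its \emph{gain} is the change in $\sur(\Phi)-\e|\Phi|$.

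We say when a valid machine \emph{accepts} a small job. In upper mode it accepts if its small load stays at most $1-\e$. In slotted mode it never accepts. Otherwise it accepts if it stays in the same state (plain, relay or gate). If it does not accept, it \emph{rejects}.

\begin{claim}\label{clm:reject}
Suppose a valid machine rejects a small job and is not slotted. Then adding it in full mode, or raising it from upper to full mode, has gain at least $0.01$.
\end{claim}

\begin{proof}
An upper machine has small load above $0.4-\e$, and its capacity grows by at most $0.385$. Otherwise, the machine's value exceeds $\tau-b-4\e$ if it is plain, $c+(1-\e-b)-2\e$ if it is a relay, and $1.19$ if it is a gate. All three exceed $1.029$.
\end{proof}

\section{Selecting sites and packages}\label{sec:select}

Our recursive procedure receives a barrier $\Phi$ with
\begin{equation}\label{eq:pre}
|\Phi|\ge1\qquad\text{and}\qquad\sur(\Phi)\ge X_0+\e|\Phi|.
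\end{equation}
The barrier contains all invalid machines, and all sites that the calls above it have not yet released. The procedure first selects $q=\lceil\kappa|\Phi|\rceil$ \emph{packages}, one at a time. A package consists of at most three \emph{sites}, which are to receive large jobs, and a \emph{plan}, which assigns \emph{exit} machines to some small jobs.

During the selection, a machine is \emph{saturated} if the planned jobs having it as exit have total size at least $\nu$. A machine is \emph{closed} if it is saturated, or a selected site, or full or slotted in $\Phi$. A small job is \emph{stuck} if all its eligible machines, other than its current one, are closed. Let $s_i$ be the total size of the stuck jobs on $i$. A machine is \emph{free} if it is outside $\Phi$, not closed, and not a relay.

\subsection{Sites}

A site \emph{admits} certain large jobs that are eligible on it. This set is fixed when the site is selected. There are five kinds of sites.

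\begin{itemize}[itemsep=1pt]
\item A \emph{slack site} is a free slack machine. It admits all eligible large jobs.
\item A \emph{slot site} is a slotted machine of $\Phi$ that is not yet selected. It admits the eligible jobs in $(b,d]$.
\item A \emph{clear site} is a free non-slack machine with no large job and $s_i\le1-\e-\eta$. It admits all eligible large jobs.
\item A \emph{join site} is a free non-slack machine with a large job. It admits an eligible large job $u$ if $s_i\le\tau-d-\max\{p_u,d\}-\eta$. Let $\ell_i$ be the least value of $\tau-d-\max\{p_u,d\}$ over the admitted jobs.
\item A \emph{transit site} is a free non-slack machine with a large job and $s_i\le1-\e-\eta$. It admits all eligible large jobs.
\end{itemize}
The first four kinds are \emph{terminal}.

A slot site is \emph{ready} when it has no job in $(b,d]$. Any other site is ready when it is light. A join site is also ready when it has at most one large job, no job larger than $d$, and small load at most $\ell_i$. \emph{Adding an admitted job to a ready site gives a valid machine.}

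A relay is \emph{open} if it is not a site of any running call. Open relays may belong to $\Phi$. The \emph{exchange graph} has the large jobs and the sites as vertices. There is an arc $u\to u'$ if $u'\neq u$ is the huge job of an open relay on which $u$ is eligible. There is an arc from $u$ to each site that admits it.

\subsection{Packages}

We maintain two linkages, which need not be disjoint from each other. The \emph{first stage} links large jobs frozen in $\Phi$ to all selected first-stage sites. The \emph{second stage} links all large jobs on the selected transit sites to all selected second-stage sites. We greedily add a package of any of the following types, provided that the two linkages, suitably rerouted, still exist.

\begin{enumerate}[label=P\arabic*.,itemsep=1pt]
\item A \emph{batch}: frozen small jobs of $\Phi$ that are neither stuck nor already planned, with total size in $[2\eta,1]$.
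\item One first-stage terminal site.
\item One first-stage transit site and, for each of its one or two large jobs, a new second-stage terminal site. These machines are distinct.
\end{enumerate}

The plan of a package contains the jobs of the batch, or all non-stuck small jobs on its clear, join and transit sites. Each planned job gets as exit another eligible machine that is not closed. Here ``stuck'' and ``closed'' refer to the moment before the package is added. In particular, an exit may be another site of the same package. A plan has total size at most $6$. Finding a package takes polynomially many flow computations.

\begin{lemma}\label{lem:select}
If~\eqref{eq:pre} holds, the greedy selection finds $q$ packages.
\end{lemma}

\begin{proof}
Suppose it stops with $r\le q-1<\kappa|\Phi|$ packages. We construct weights that contradict~\eqref{eq:cover}. Call a machine \emph{exceptional} if it is saturated or a selected site. There are at most $3r+6r/\nu$ of these.

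\medskip\noindent\emph{The first stage.}
Let $D_1$ and $C_1$ be given by Fact~\ref{fact:link}(ii) for the first stage, so $|C_1|\le r$. Since P2 does not apply, no possible terminal site admits a job of $D_1$. Let $\T$ be the set of possible transit sites on which some job of $D_1$ is eligible. For $i\in\T$, let $\Lambda_i$ be its set of large jobs.

\medskip\noindent\emph{The second stage.}
Let $\Lambda_0$ be the large jobs on the selected transit sites. As targets, take the selected second-stage sites and all possible terminal sites outside $\T$. The set $\Lambda_0$ can be linked in full. Since P3 does not apply, $\Lambda_0\cup\Lambda_i$ cannot be linked in full for any $i\in\T$. By submodularity, the maximum linkage from $\Lambda_0\cup\bigcup_{i\in\T}\Lambda_i$ has size at most $2r+\sum_{i\in\T}(|\Lambda_i|-1)$. Let $C_2$ be a set of at most this many vertices that meets all paths from these sources to the targets. Let $D_2$ be the jobs reachable from these sources by paths avoiding $C_2$.

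\medskip\noindent\emph{Weights.}
Set $\omega_j=z_j$ on $D_1$ and $\omega_j=0.32$ on $D_2\setminus D_1$. Set $\omega_j=p_j$ for each stuck job that is frozen in $\Phi$ or lies on a non-exceptional machine outside $\Phi$. All other weights are $0$. The only small jobs of positive weight that are eligible on a non-closed machine are its own.

The \emph{credit} of a machine is the weight of its jobs plus the following extras:
\begin{itemize}[noitemsep]
\item $z_j$ for each of its jobs in $C_1$;
\item $0.32$ for each of its jobs in $C_2$, and $0.32$ if the machine itself is in $C_2$;
\item $1$ if it is exceptional;
\item the size of its frozen small jobs that are not stuck.
\end{itemize}
Since P1 does not apply, the last item totals at most $r+2\eta$ over all machines. Let $\Delta_i$ be the credit of $i$ minus $E_i(\omega)$. We claim that $\Delta_i$ is at least the surplus of $i$ for $i\in\Phi$, at least $0.32(|\Lambda_i|-1)$ for $i\in\T$, and at least $0$ otherwise. This is clear for exceptional machines, so consider the others.

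\begin{enumerate}[(1),itemsep=1pt]
\item \emph{$i\in\Phi$.} Its credit covers the value of its frozen jobs. If $i$ is upper, no small job of positive weight is eligible on it. If $i$ is slotted, no job of $D_1$ in $(b,d]$ is eligible on it. Such a job of $D_2$ is eligible only if $i\in C_2$, and then the extra $0.32$ pays for it. The rest of $E_i(\omega)$ is at most the capacity.

\item \emph{$i\notin\Phi$ is a relay.} Its huge job has an arc from every other eligible large job $g$. That job therefore contributes at least $\omega_g$ to the credit, and~\eqref{eq:config} applies.

\item \emph{$i$ is free and slack.} No job of $D_1$ is eligible on it, and a job of $D_2$ is eligible only if $i\in C_2$. Again~\eqref{eq:config} applies.

\item \emph{$i$ is free and not slack, and $s_i>1-\e-\eta$.} Every large $g$ has $\omega_g+1-p_g\le1-2\e\le s_i$. So $E_i(\omega)\le s_i$.

\item \emph{$i$ is free and not slack, $s_i\le1-\e-\eta$, and $i$ has no large job.} It is a possible clear site, and we argue as in (3).

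\item \emph{$i$ is a possible transit site.} If $i$, viewed as a join site, does not admit an eligible large job $g$, then
\begin{equation}\label{eq:push}
s_i-(1-p_g)>1-2\e-d-(d-p_g)^+>0.33 .
\end{equation}
Suppose $i\notin\T$. Then no job of $D_1$ is eligible on it. Either $i\in C_2$, or~\eqref{eq:push} holds for all eligible $g\in D_2$. In both cases $\Delta_i\ge0$.

Suppose $i\in\T$. For eligible $g\in D_1$, inequality~\eqref{eq:push} gives $\omega_g+1-p_g\le s_i+c-0.33\le s_i+0.32$. All other $g$ have $\omega_g\le0.32$. So $E_i(\omega)\le s_i+0.32$. As $\Lambda_i\subseteq D_2\cup C_2$, the credit is at least $s_i+0.32|\Lambda_i|$.
\end{enumerate}

We sum over all machines and apply~\eqref{eq:cover}:
\[
\sur(\Phi)+0.32\sum_{i\in\T}(|\Lambda_i|-1)\le X_0+|C_1|+0.32|C_2|+(3r+6r/\nu)+r+2\eta .
\]
By the bound on $|C_2|$, this yields $\sur(\Phi)\le X_0+2\eta+7r/\nu<X_0+\e|\Phi|$, contradicting~\eqref{eq:pre}.
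\end{proof}

\section{The recursive procedure: proof of Theorem~\ref{thm:repair}}\label{sec:reduce}

\begin{theorem}\label{thm:reduce}
Suppose $\Phi$ is as in Section~\ref{sec:select} and satisfies~\eqref{eq:pre}. Then $\Red(\Phi)$ runs in polynomial time and lowers the value of the jobs frozen in $\Phi$ by at least $\theta\kappa|\Phi|$. Valid machines stay valid, and invalid machines only lose jobs.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:repair}}]
Let $\Phi$ consist of the invalid machines, in full mode. While~\eqref{eq:pre} holds, call $\Red(\Phi)$ and recompute $\Phi$. The value on invalid machines is initially at most $n$, and each call lowers it by a constant. Let $B$ be the final set of invalid machines. Either $B=\emptyset$, or $0.19|B|\le\sur(\Phi)<X_0+2\e|B|$. So $|B|\le6X_0\le18X$ by Claim~\ref{clm:x0}.
\end{proof}

\subsection{Algorithm}

A selected site is \emph{live} until it is \emph{released}. Within a package, we order the clear and join sites first, then the slack and slot sites, and the transit site last.

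A planned job is \emph{pending} until it leaves its machine or that machine, being a site, is released. A pending job \emph{waits} if its exit is a live site of another package, or an earlier live site of its own package.

A live site has a mode, determined by its current jobs.
\begin{itemize}[noitemsep]
\item It is slotted if it is a coarse join site with a job larger than $d$.
\item It is upper if it is a fine join site whose only large job is larger than $d$, or a transit site whose only large job is huge.
\item It is full otherwise.
\end{itemize}

\paragraph{Filling a ready site.}
List the running calls from the outermost to the current one. Each call contributes two \emph{classes} of large jobs: first those frozen in its barrier, and then those on its live transit sites. Take the earliest class that has a path to the site in the exchange graph.

If it is a barrier class, choose a shortest such path. If it is a transit class, take a maximum linkage from this class to the live second-stage sites of its call together with our site. By Fact~\ref{fact:link}(i) we may assume that it covers our site. Choose its path to our site.

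Now shift along the path. Each job replaces the next one on its relay, and the last job enters the site. All machines involved stay valid.

\paragraph{Procedure $\Red(\Phi)$.}
Select $q$ packages as in Section~\ref{sec:select}. Then repeat the following steps.
\begin{enumerate}[label=R\arabic*.,itemsep=1pt]
\item {\bf Clean-up.} Apply the first applicable rule below, until none applies.
\begin{enumerate}[(a),noitemsep]
\item If the live sites of a stage cannot all be covered by a linkage, release those missed by a maximum linkage. The second-stage sources are the large jobs on the live transit sites.
\item If a live site is ready, fill it and release it.
\item If a pending job does not wait and its exit accepts it, move it there. If the exit is a later live site of the same package, the job becomes pending again, with its previous machine as exit.
\end{enumerate}
\item {\bf Stopping.} If the value frozen in $\Phi$ has dropped by at least $\theta q$ since this call began, release all sites and return.
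\item {\bf Recursion.} Form $\Phi'$ from $\Phi$ by adding the live sites in their modes. Then put in full mode every non-slotted machine that rejects a non-waiting pending job. Call $\Red(\Phi')$.
\end{enumerate}

\subsection{Analysis}

Modes only become stronger in deeper calls. So a deeper call adds to a machine of $\Phi$ only what its mode permits, apart from exchanges on open relays. Each call selects its sites among non-relays or existing sites, so a selection never closes an open relay. Moving a small job never destroys a relay.

We first show that deeper calls damage the linkages of a call only by making progress for it. A fill is a \emph{$\Phi$-fill} if its path starts at a job frozen in $\Phi$.

\begin{lemma}\label{lem:damage}
During $\Red(\Phi)$, the value frozen in $\Phi$ never increases, and each $\Phi$-fill lowers it by more than $1/2$. Suppose there have been $x$ such fills when R3 is reached. Then at most $3x$ first-stage sites have been released. Moreover, the number of large jobs on live transit sites exceeds the number of live second-stage sites by at most $3x$.
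\end{lemma}

\begin{proof}
Small jobs never move into a frozen part of $\Phi$, and neither does the last job of a fill. If a fill passes through a relay of $\Phi$, then the huge job of that relay has a path to the site. The fill is then a $\Phi$-fill, by the choice of class. An exchange on a relay removes value $c$ and adds at most $c$. So a $\Phi$-fill lowers the frozen value by at least the value of its first job.

Next, we show that any fill lowers the maximum linkage of either stage by at most $2$, if the targets are kept fixed. Consider the sources and the huge jobs of open relays. Call an open relay \emph{required} if its huge job is not a source. A linkage covering $k$ targets corresponds to a matching of these jobs to open relays and targets that covers all required relays and $k$ targets.

A fill removes at most two jobs from this system: its last job, and its first job if that job is medium. Relays may also disappear, which does no harm, or appear together with their own jobs. So the old matching leaves at most two required relays or targets uncovered. We cover a required relay again by giving it the job it currently holds, and repeat this with any required relay that loses its job. This ends after uncovering at most one target. The loss is therefore at most $2$. Releasing the filled site costs at most one more.

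It remains to treat fills that are not $\Phi$-fills. The path of such a fill contains no vertex reachable from an earlier class. So it leaves the first stage intact. If its class comes after the transit class of this call, it leaves the second stage intact too. If its class is this transit class, the other paths of the chosen maximum linkage survive, so the number of unlinked transit jobs does not grow. Releasing a transit site does not increase this number either. Finally, rule (a) reduces the live sites of a stage to a maximum linkage without shrinking that linkage.
\end{proof}

\begin{lemma}\label{lem:sites}
In step R3, adding the live sites in their modes has the following gains.
\begin{enumerate}[(i),noitemsep]
\item A slack or slot site has gain at least $\mu/2$.
\item A transit site has gain at least $-5\e$. If it has no large job, its pending jobs have size more than $\eta$.
\item A clear or join site has gain at least $0.01$, or else it has gain at least $-0.0011$ and pending jobs of size more than $\eta$.
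\end{enumerate}
\end{lemma}

\begin{proof}
No live site is ready. A slack site is plain with load above $1-\e$, so its value exceeds $1-5\e$, against capacity $1-\mu$. A slot site has a job in $(b,d]$, which becomes frozen while the capacity grows by $0.58$. This proves (i).

A site with two large jobs in full mode has surplus above $0.19$. A slotted site has surplus at least $c-0.42$. An upper site has surplus at least $0$, and at least $c-0.615$ if it is fine.

In the remaining cases the site is full and has at most one large job. If that job is huge, we have a join site and the job has size at most $d$. The small load then exceeds $\ell_i\ge1-\e-d$, so the surplus exceeds $c-d-\e$. If there is no huge job, the load exceeds $1-\e$ and the surplus exceeds $-3\e$. This gives all the bounds on gains.

A site in these remaining cases has never been upper, because an upper site is ready as soon as its huge job leaves. So its non-pending small jobs are among those that were stuck when it was selected. Their size is at most $\ell_i-\eta$ for a join site, and at most $1-\e-\eta$ otherwise. A join site that is not ready has small load above $\ell_i$ in these cases. A clear or transit site with no large job has small load above $1-\e$. So the pending size exceeds $\eta$.
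\end{proof}

\begin{lemma}\label{lem:grow}
In step R3, the barrier $\Phi'$ satisfies~\eqref{eq:pre}, and $|\Phi'|\ge|\Phi|+10^{-8}q$.
\end{lemma}

\begin{proof}
We show that the total gain from $\Phi$ to $\Phi'$ is at least $10^{-7}q$. This suffices. Indeed, $\sur(\Phi)$ has dropped by less than $\theta q$ since the call began, and each added unit of size adds at most $2$ to the surplus.

\medskip\noindent\emph{Sharing the gains.}
Call a machine \emph{rejecting} if it rejects a non-waiting pending job. Its total gain is at least $0.01$, by Claim~\ref{clm:reject} and the proof of Lemma~\ref{lem:sites}. A package \emph{owns} a machine if it selected that machine as a site or saturated it. A machine has at most one owner, since it is closed afterwards.

Call a planned job \emph{minor} if its exit was still unsaturated right after its package was added. The minor jobs with a given exit have total size below $\nu$. The exit of any other pending job is owned by the job's package.

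A rejecting machine gives $0.005$ to its owner. It also gives $0.005\,p_j/\nu$ to the package of each minor job $j$ that it rejects. A non-rejecting live site gives its gain to its package.

A job whose exit is a site of another package is minor. Call a package \emph{spoiled} if such jobs have size more than $\eta/2$ in its plan. There are at most $3q$ sites, so at most $6q\nu/\eta$ packages are spoiled.

\medskip\noindent\emph{Packages that pay.}
Call a package \emph{active} if it has a live terminal site, or a live transit site with no large job, or a batch with pending size at least $\eta$. We claim that an active, unspoiled package receives at least $\mu/4$.

Suppose it has a live clear or join site, and take the first one. If this site is rejecting or has gain at least $0.01$, it gives the package at least $0.005$. Otherwise it has pending size more than $\eta$, and none of these jobs waits for its own package. So jobs of size at least $\eta/2$ are rejected. Either one of them is rejected by a machine that the package owns, or they are all minor. In both cases the package receives at least $0.005$ from rejecting machines. Its sites cost at most $0.0022+5\e$, so the claim holds.

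If it has no live clear or join site but has a live slack or slot site, it receives at least $\mu/2-5\e$. In the remaining cases, the argument above applies to its transit site or its batch.

Finally, an inactive package receives at least $-5\e$, and any package receives at least $-0.003$.

\medskip\noindent\emph{Counting active packages.}
The number $x$ of $\Phi$-fills is below $2\theta q$. At most $\theta q/\eta$ batches are inactive, since each has lost frozen value at least $\eta$. Let $a$ count the active batches and the live first-stage terminal sites. Let $t_0$ and $t_1$ count the live transit sites without and with a large job. By Lemma~\ref{lem:damage},
\[
a+t_0+t_1\ge q-\theta q/\eta-3x,
\]
and at least $t_1-3x$ second-stage sites are live. A package has at most two second-stage sites. So the number of active packages is at least
\[
a+\max\{t_0,(t_1-3x)/2\}\ge(q-\theta q/\eta-6x)/3 .
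\]
At least $q/4$ of them are unspoiled. The total gain is therefore at least
\[
q\mu/16-5\e q-0.003\cdot6q\nu/\eta\ge10^{-7}q .\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:reduce}}]
Barriers have size at most $2m$, and by Lemma~\ref{lem:grow} they grow with each level of recursion. We use downward induction on $|\Phi|$. The selection succeeds by Lemma~\ref{lem:select}, and each recursive call meets the precondition by Lemma~\ref{lem:grow}. If the procedure returns, it has made the required progress by R2. It remains to bound the running time.

Let $\Phi'_1,\Phi'_2,\dots$ be the barriers on which $\Red(\Phi)$ recurses. We claim that, for an absolute constant $K$,
\begin{equation}\label{eq:tail}
\sum_{k\ge h}|\Phi'_k|\le K|\Phi'_h|\qquad\text{for every }h.
\end{equation}
Consider the jobs that are frozen in the current $\Phi'$ but not in $\Phi$. Before the $h$th call, their value is at most $2|\Phi'_h|$. Afterwards, this value and $|\Phi'|$ can increase only in two ways.
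\begin{itemize}[noitemsep]
\item Rule (c) moves a job. Each planned job is moved at most twice, so this adds $O(q)$ in total.
\item A site changes its mode, or is released and becomes a rejecting exit. This happens $O(1)$ times for each of the at most $3q$ sites.
\end{itemize}
There is no other way. An exit that is not a site and is not rejecting in step R3 has no pending job, and it never gets one later.

The $k$th call removes frozen value at least $\theta\kappa|\Phi'_k|$. The calls before the last one remove less than $\theta q$ of it from $\Phi$ in total. The last barrier has size at most $|\Phi'_h|+O(q)$. As $q\le|\Phi|\le|\Phi'_h|$, inequality~\eqref{eq:tail} follows.

By~\eqref{eq:tail}, for each $y$ at most $2K$ of these barriers have size in $[y,2y]$. By Lemma~\ref{lem:grow}, they all have size at least $(1+10^{-8}\kappa)|\Phi|$. So for a sufficiently large absolute constant $\alpha$,
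\[
\sum_k\bigl(|\Phi|/|\Phi'_k|\bigr)^{\alpha}\le\tfrac12 .
\]
By induction, $\Red(\Phi)$ generates at most $2(2m/|\Phi|)^\alpha$ calls, including itself. Each call does polynomial work outside its recursive calls.
\end{proof}

\end{document}
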